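\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\SL}{\sqrt{L}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Trapping and Bochner--Riesz means]{Trapping, sharp spectral multipliers and the critical index of Bochner--Riesz means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplacian on manifolds and exterior domains of dimension $n\ge3$ that are Euclidean outside a compact set. The sharp multiplier theorems known in this setting assume that no geodesic is trapped. We remove this assumption and show that summability is governed by the time a wave can spend in a compact set. If that time grows more slowly than every power of the frequency, the Euclidean critical index persists wherever Sogge's cluster estimate holds in the Stein--Tomas range. If it is not polynomially bounded, as happens for stable trapping, then the Bochner--Riesz means of order $\delta$ are uniformly bounded on $L^p$, $1\le p\le\infty$, if and only if $\delta\ge n|1/p-1/2|$. In particular, a smooth compactly supported change of the metric of $\RR^n$ can raise the threshold in H\"ormander's theorem from $n/2$ to $(n+1)/2$.
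\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The model for most spectral multiplier theorems is the one of H\"ormander \cite{Ho}. It says that $F(\sqrt{-\Delta})$ is bounded on $L^r(\RR^n)$ for all $1<r<\infty$ as soon as
\begin{equation}\label{hor}
\sup_{t>0}\|\eta(\cdot)F(t\,\cdot)\|_{W^{\beta,2}}<\infty
\end{equation}
for some $\beta>n/2$, where $\eta\in C_c^\infty(0,\infty)$ is a fixed non-zero function. Results of this kind are usually tested on the Bochner--Riesz means
$$S_R^\delta(L)=(1-L/R^2)_+^\delta$$
of a non-negative self-adjoint operator $L$. We write
$$\gamma=\Big|\frac1p-\frac12\Big|,\qquad
\delta_L(p)=\inf\Big\{\delta\ge0:\ \sup_{R>0}\|S_R^\delta(L)\|_{p\to p}<\infty\Big\}.$$

For the Euclidean Laplacian the critical index $\delta_L(p)$ is at least $n\gamma-1/2$, by Herz \cite{He}. The Stein--Tomas restriction theorem gives equality for $1\le p\le p_0$, where $p_0=2(n+1)/(n+3)$; see \cite{F}. Sogge \cite{So1} proved the same on closed manifolds. Gaussian heat kernel bounds alone give $\delta_L(p)\le n\gamma$, see \cite{DOS}, and the one-dimensional harmonic oscillator shows that they do not imply the Euclidean value \cite{Th}. It is a basic problem to decide, for a given operator, how much of the remaining half derivative can be gained.

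We consider the standard operators of scattering theory. Let $M$ be a complete connected smooth Riemannian manifold of dimension $n\ge3$, with compact smooth boundary, possibly empty. Assume that the complement of some compact set is isometric to $\{x\in\RR^n:|x|>1\}$. Let $L$ be the non-negative Laplace--Beltrami operator, with the Dirichlet or the Neumann condition. Compactly supported metric perturbations of $\RR^n$ and exterior domains are of this form, up to scaling.

Guillarmou, Hassell and Sikora \cite{GHS} proved the Stein--Tomas estimate for the spectral measure on \emph{non-trapping} asymptotically conic manifolds, and deduced the Euclidean index for $p\le p_0$. Chen, Ouhabaz, Sikora and Yan \cite{COSY} then showed that a restriction type estimate on balls and finite propagation speed suffice, in great generality, for singular multipliers and weak-type endpoint bounds. Their application to these manifolds again excludes trapping. In fact the restriction estimate can fail by an exponential factor when trapping is present \cite[Section 8]{GHS}. Since that estimate is only a sufficient condition, this does not say what happens to the multiplier theorems. For trapping geometries the general bounds have remained
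\begin{equation}\label{gap}
n\gamma-\tfrac12\le\delta_L(p)\le n\gamma .
\end{equation}
To our knowledge it was open whether trapping can change the index at all. We show that both ends of \eqref{gap} occur, and we characterize the geometries for which the upper end is attained.

Let $E$ be the spectral resolution of $\SL$, and let $P_K$ be multiplication by the indicator function of a large compact set $K$, to be fixed in Section \ref{sec2}. Put
\begin{equation}\label{kappa}
\tau(\la)=\|P_K\,dE(\la)\,P_K\|_{2\to2},\qquad
\kappa=\limsup_{\la\to\infty}\frac{\log(1+\tau(\la))}{\log\la}\in[0,\infty].
\end{equation}
By Kato's theory of smooth operators \cite{Ka}, $2\pi\tau(\la)$ is the longest mean time that a wave of frequency $\la$ can spend in $K$. The exponent $\kappa$ vanishes without trapping, and also for the standard kinds of hyperbolic trapping. It is infinite in the presence of a non-resonant elliptic closed geodesic. Examples are given in Part 3. Our first result solves the Bochner--Riesz problem for every $p$ when $\kappa=\infty$.

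\medskip
\noindent{\bf Theorem A.} {\it Let $1\le p\le\infty$ and $\delta\ge0$.
\begin{itemize}
\item[(i)] On every $M$ as above, the operators $S_R^\delta(L)$ are bounded on $L^p(M)$, uniformly in $R$, if $\delta\ge n\gamma$.
\item[(ii)] If $\kappa=\infty$ and $\delta<n\gamma$, they are not uniformly bounded. If in addition $p<2$, there is a smooth compactly supported $f$ such that
$$\limsup_{R\to\infty}\|S_R^\delta(L)f\|_p=\infty .$$
\end{itemize}}
\medskip

Assertion (i) includes the endpoint, even on $L^1$. At $\delta=n\gamma$ the general theory \cite[Theorem 5.1]{COSY} gives only weak type. Our proof uses the spatial decomposition of Christ \cite{Ch} and Tao \cite{T1}, in the abstract form found in \cite{COSY}. The new point is a count of scales. Burq's exponential resolvent bound \cite{B1} leaves $O(R)$ dyadic scales that matter. Summing over them costs $R^{1/2}$, and this is exactly what the unit cluster estimate gains.

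For the next theorem, let $M_\flat$ be the compact manifold obtained by cutting $M$ along a large cube and identifying opposite faces. Let $L_\flat$ be its Laplacian, with the same boundary condition. We call $p\in[1,p_0]$ \emph{admissible} if
\begin{equation}\label{Sp}
\|E_{\sqrt{L_\flat}}[\la,\la+1]\|_{p\to2}\le C(1+\la)^{\sigma},\qquad \sigma=\sigma(p)=n\gamma-\tfrac12 .
\end{equation}
Every $p\in[1,p_0]$ is admissible if $\partial M$ is empty \cite{So2} or strictly geodesically concave \cite{SS1,Ar}. For an arbitrary smooth boundary, $p$ is admissible if $p'\ge4$ and $n\ge4$, or if $p'\ge5$ and $n=3$ \cite{SS2}. In particular $p=1$ is always admissible.

\medskip
\noindent{\bf Theorem B.} {\it Let $p$ be admissible and let
$\beta>n\gamma+\frac12-\frac1{2(1+\kappa)}$.
\begin{itemize}
\item[(i)] {\bf Compactly supported multipliers:} If $F$ is even and $\supp F\subset[-1,1]$, then $\sup_{t>0}\|F(t\SL)\|_{p\to p}\le C\|F\|_{W^{\beta,2}}$.
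\item[(ii)] {\bf General multipliers:} If $F$ satisfies \eqref{hor}, then $F(\SL)$ is bounded on $L^r(M)$ for $p<r<p'$.
\item[(iii)] {\bf Sharpness:} If $\kappa=0$ or $\kappa=\infty$, the threshold for $\beta$ in {\rm(i)} cannot be lowered. If $\kappa=0$, then $\delta_L(p)=n\gamma-1/2$.
\end{itemize}}
\medskip

The proof follows the scheme of \cite{COSY}, with two restriction type estimates in place of one. The first is insensitive to trapping but sees only unit spectral windows. The second sees all windows and loses the factor $\tau(\la)$. Burq, Guillarmou and Hassell \cite{BGH} combined short-time estimates with local smoothing in a similar way for the Schr\"odinger equation. Related spectral projection bounds appear in \cite{Zh}.

Finally, the gain over the upper end of \eqref{gap} is always comparable to $\gamma/(1+\kappa)$.

\medskip
\noindent{\bf Theorem C.} {\it For every $M$ as above and $1\le p\le\infty$,
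$$\frac{\gamma}{1+\kappa}\ \le\ n\gamma-\delta_L(p)\ \le\ \frac{(2n-1)\gamma}{1+\kappa}.$$
Thus, for any $p\ne2$, one has $\delta_L(p)=n\gamma$ if and only if $\kappa=\infty$.}
\medskip

The lower bounds for $\delta_L(p)$ come from reversing the central step of \cite{COSY}. There an $L^p\to L^2$ bound is turned into an $L^p\to L^p$ bound by H\"older's inequality on the ball that waves can reach. We show that for a long-lived state this step loses at most a power of the frequency, because the radiation leaking from $K$ fills the ball. A related converse in Euclidean space is Tao's theorem that the Bochner--Riesz conjecture implies the restriction conjecture \cite{T2}. The effect of several ends, which is a different mechanism, is studied for a model operator in \cite{CHSY}.

We do not determine the exact index when $0<\kappa<\infty$, or when $\kappa=0$ and neither $p$ nor $p'$ is admissible. Part 1 contains the positive results, Part 2 the necessary conditions, and Part 3 the examples. Results of \cite{COSY} are numbered as in its arXiv version.

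\part{Restriction estimates under trapping imply spectral multipliers}

\section{Preliminaries}\label{sec2}

For $s\ge1$ let $M_s=M\setminus\{|x|>s\}$. Balls of radius $r$ for the distance $d$ of $M$ have volume comparable to $r^n$. We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $M$ and on the exponents, but not on frequencies, scales or functions.

\medskip
\noindent{\bf 2.1. Finite propagation speed.}
The wave group of $L$ propagates with speed one. Hence \cite[Lemmas 2.1 and 3.8]{COSY} give the following.

\begin{lemma}\label{loc}
Let $H$ be even, with $\hat H\in L^1$ supported in $[-r,r]$. Then the kernel of $H(\SL)$ vanishes where $d(x,y)>r$, and for $1\le p<2$
$$\|H(\SL)\|_{p\to p}\lesssim r^{n\gamma}\|H(\SL)\|_{p\to2}.$$
\end{lemma}

Fix an even Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\supp\hat\psi\subset[-1,1]$. Put
$$\Phi_\la(s)=\psi(s-\la)+\psi(s+\la).$$
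The operator $\Phi_\la(\SL)$ enlarges supports by at most one.

\medskip
\noindent{\bf 2.2. Resolvent estimates.}
We use the standard scattering theory of $L$; see for instance \cite{B1,DZ}. The spectrum is purely absolutely continuous. For $\la>0$ the resolvents $G_\pm(\la)=(L-\la^2\mp i0)^{-1}$ map $L^2_{\rm comp}$ to $L^2_{\rm loc}$, and
\begin{equation}\label{stone}
dE(\la)=\frac{\la}{\pi i}\big(G_+(\la)-G_-(\la)\big).
\end{equation}
There is $\rho>1$ such that, with $A=\{\rho\le|x|\le\rho+3\}$ and $K=M_{\rho+5}$,
\begin{equation}\label{burq}
\|P_KG_\pm(\la)P_K\|_{2\to2}\lesssim e^{C\la},\qquad
\|P_AG_\pm(\la)P_A\|_{2\to2}\lesssim(1+\la)^{-1}
\end{equation}
for all $\la>0$. For large $\la$ these are the estimates of Burq \cite{B1,B2} and Cardoso and Vodev \cite{CV}, which make no assumption on the flow. For bounded $\la$ they are classical; we recall below why they hold as $\la\to0$. This $K$ is the set used in \eqref{kappa}. By \eqref{stone} and \eqref{burq},
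\begin{equation}\label{tauexp}
\tau(\la)\lesssim e^{C\la}.
\end{equation}

Let $G^0_\pm(\la)$ be the Euclidean resolvents. Their kernels satisfy
\begin{equation}\label{ker}
|G^0_\pm(\la)(x,y)|\lesssim|x-y|^{2-n}+\la^{(n-3)/2}|x-y|^{-(n-1)/2}.
\end{equation}
Fix a smooth $\chi$ equal to one on $M_{\rho+1}$ and to zero for $|x|\ge\rho+2$. Let $f$ be supported in $K$ and $v=G_\pm(\la)f$. Uniqueness under the radiation condition and Caccioppoli's inequality give
\begin{equation}\label{ext}
\begin{gathered}
(1-\chi)v=G^0_\pm(\la)g_\pm,\qquad g_\pm=(1-\chi)f-[L,\chi]v,\\
\|g_\pm\|_2\lesssim\|f\|_2+(1+\la)\|P_Av\|_2 .
\end{gathered}
\end{equation}

If \eqref{burq} failed as $\la\to0$, then \eqref{ker}, \eqref{ext} and elliptic compactness would produce a non-zero harmonic function that satisfies the boundary condition and is $O(|x|^{2-n})$. The maximum principle excludes this.

\medskip
\noindent{\bf 2.3. Generalized eigenfunctions.}
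For $a\in L^2(\mathbb S^{n-1})$ define
\begin{gather*}
U_0(\la)a(x)=(2\pi)^{-n/2}\la^{(n-1)/2}\int_{\mathbb S^{n-1}}e^{i\la x\cdot\omega}a(\omega)\,d\omega,\\
U(\la)=(1-\chi)U_0(\la)+G_+(\la)[L,\chi]U_0(\la).
\end{gather*}
Then $U(\la)a$ solves $(L-\la^2)u=0$ with the boundary condition, and
\begin{equation}\label{UU}
dE(\la)=U(\la)U(\la)^*.
\end{equation}
Indeed, for compactly supported $f$ and $g_-$ as in \eqref{ext}, we have $U(\la)^*f=U_0(\la)^*g_-$. By Green's formula the imaginary parts of $\langle G_-f,f\rangle$ and $\langle G^0_-g_-,g_-\rangle$ are the same flux at infinity. So \eqref{UU} follows from \eqref{stone} and its Euclidean counterpart.

We need three Euclidean estimates. The Stein--Tomas theorem says that
\begin{equation}\label{ST}
\|U_0(\la)\|_{2\to p'}\lesssim\la^{\sigma(p)},\qquad\la>0,\quad 1\le p\le p_0 .
\end{equation}
Now let $\la,s\ge1$. Let $v$ be either $U_0(\la)a$ with $\|a\|_2=1$, or $\la G^0_\pm(\la)g$ with $\|g\|_2=1$ and $g$ supported in $\{|x|\le\rho+5\}$. Then
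\begin{gather}
\|v\|_{L^2(|x|\le s)}+\la^{-1}\|\nabla v\|_{L^2(|x|\le s)}\lesssim s^{1/2},\label{AH}\\
\|v\|_{p_0'}\lesssim\la^{\sigma(p_0)}.\label{RV}
\end{gather}
The first bound is due to Agmon and H\"ormander \cite{AH}. For the resolvent, the second is the rescaled form of the Ruiz--Vega estimate, by which $G^0_\pm(1)$ maps the Agmon--H\"ormander space $B$ to $L^{p_0'}$; see \cite{RV,IS}.

\begin{lemma}\label{out}
Let $u=U(\la)a$ with $\|a\|_2=1$. Then $\|P_Au\|_2\lesssim1$ for all $\la>0$. For $\la\ge1$, the bounds \eqref{AH} and \eqref{RV} hold for $u$ on the region $|x|\ge\rho+2$.
\end{lemma}

\noindent{\bf Proof.}
The first claim follows from \eqref{UU}, \eqref{stone} and \eqref{burq}. For $\la\ge1$ it gives $\|[L,\chi]u\|_2\lesssim\la$. The function $(1-\chi)u-U_0(\la)a$ is outgoing, so
$$(1-\chi)u=U_0(\la)a-G^0_+(\la)[L,\chi]u .$$
Apply \eqref{AH} and \eqref{RV} to both terms. \hfill$\Box$

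\medskip
In particular, $\kappa$ does not change if $K$ is enlarged.

\section{Restriction type estimates}\label{sec3}

\begin{proposition}\label{restr}
Let $p$ be admissible. Then for all $\la>0$
\begin{gather}
\|E[\la,\la+1]\|_{p\to2}\lesssim(1+\la)^{\sigma},\label{R1}\\
\|dE(\la)\|_{p\to p'}\lesssim\la^{2\sigma}(1+\tau(\la)),\label{R2}\\
\|E[0,\la]\|_{p\to2}\lesssim\la^{n\gamma}.\label{R3}
\end{gather}
\end{proposition}

Without boundary, \eqref{R1} and the low energy case of \eqref{R2} are contained in \cite{GHS}.

\medskip
\noindent{\bf Proof.}
On functions supported in $K$, the operator $\Phi_\la(\SL)$ agrees with $\Phi_\la(\sqrt{L_\flat})$. On functions supported outside $K$ it agrees with $\Phi_\la(\sqrt{-\Delta})$. Summing \eqref{Sp} and \eqref{ST} over the spectrum, we obtain
\begin{equation}\label{Phi}
\|\Phi_\la(\SL)\|_{p\to2}\lesssim(1+\la)^\sigma .
\end{equation}
Since $\Phi_\la\ge1$ on $[\la,\la+1]$, this proves \eqref{R1}.

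By \eqref{UU}, estimate \eqref{R2} amounts to
$$\|u\|_{p'}\lesssim\la^\sigma(1+\tau(\la))^{1/2},\qquad u=U(\la)a,\quad\|a\|_2=1 .$$

\smallskip
\noindent{\it Case} (1). $\la\ge1$.
By finite propagation speed, $\cos(t\SL)P_Ku=\cos(t\la)u$ on $M_{\rho+3}$ for $|t|\le1$. Hence $\Phi_\la(\la)u=\Phi_\la(\SL)P_Ku$ on that set. The dual of \eqref{Phi} gives
$$\|u\|_{L^{p'}(M_{\rho+3})}\lesssim\la^\sigma\|P_Ku\|_2\le\la^\sigma\tau(\la)^{1/2}.$$
On $|x|\ge\rho+3$ we apply interior elliptic estimates on balls of radius $1/(2\la)$, followed by Lemma \ref{out}:
$$\|u\|_{L^{p'}(|x|\ge\rho+3)}\lesssim\la^{n(1/p_0'-1/p')}\|u\|_{L^{p_0'}(|x|\ge\rho+2)}\lesssim\la^\sigma .$$

\smallskip
\noindent{\it Case} (2). $\la\le1$.
The term $(1-\chi)U_0(\la)a$ is controlled by \eqref{ST}. The function $f=[L,\chi]U_0(\la)a$ is supported in $A$, and each of its derivatives is $O(\la^{(n-1)/2})$. Let $v=G_+(\la)f$. By \eqref{burq} and elliptic regularity, $v$ and $\nabla v$ are $O(\la^{(n-1)/2})$ on $M_{\rho+4}$. Since $n\ge3$, \eqref{ext} and \eqref{ker} then give
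$$|v(x)|\lesssim\la^{(n-1)/2}|x|^{-(n-1)/2}\qquad\text{for }|x|\ge\rho+4 .$$
As $p'>2n/(n-1)$ and $\sigma\le(n-1)/2$, we get $\|v\|_{p'}\lesssim\la^\sigma$. This proves \eqref{R2}.

Finally $2\sigma+1=2n\gamma$. So \eqref{R3} follows from \eqref{R2} and \eqref{tauexp} when $\la\le1$, and then from \eqref{R1} and orthogonality when $\la\ge1$. \hfill$\Box$

\section{Sharp spectral multipliers}\label{sec4}

In this section we prove assertions (i) and (ii) of Theorem B, and the following consequence.

\begin{coro}\label{upper}
If $p$ is admissible, then $\delta_L(p)\le n\gamma-\frac1{2(1+\kappa)}$. For every $p\in[1,\infty]$ one has $\delta_L(p)\le n\gamma-\frac{\gamma}{1+\kappa}$.
\end{coro}

\noindent{\bf Proof of Theorem B, (i) and (ii).}
If $\kappa<\infty$, choose $k>\kappa$ such that $\theta=k/(1+k)$ satisfies $\beta>n\gamma+\theta/2$. Then $\tau(\la)\lesssim(1+\la)^k$. If $\kappa=\infty$, put $\theta=1$.

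Let $F=\sum_{\ell\ge0}F_\ell$ be a smooth Littlewood--Paley decomposition into even functions, with $\supp\hat F_\ell\subset[-2^\ell,2^\ell]$. Fix $t=1/R$ and put
$$H=F_\ell(\cdot/R),\qquad r=2^\ell/R .$$
Then $\supp\hat H\subset[-r,r]$ and $\|H\|_2^2=R\|F_\ell\|_2^2$.

Since $\supp F\subset[-1,1]$, we have $|F_\ell(s)|\le C_j(2^\ell s)^{-j}\|F\|_2$ for $s\ge2$ and every $j$. A dyadic decomposition and \eqref{R3} give
\begin{equation}\label{tail}
\|H(\SL)E(2R,\infty)\|_{p\to2}\lesssim2^{-\ell n}R^{n\gamma}\|F\|_2 .
\end{equation}
We claim that
\begin{equation}\label{main}
X:=\|H(\SL)E[0,2R]\|_{p\to2}^2\lesssim R^{2\sigma}2^{\ell\theta}\|H\|_2^2 .
\end{equation}
By the $T^*T$ identity and \eqref{R2},
\begin{equation}\label{X1}
X\lesssim R^{2\sigma}\|H\|_2^2\sup_{\la\le2R}(1+\tau(\la)).
\end{equation}
This proves \eqref{main} for $R\le1$. For $R\ge1$, orthogonality and \eqref{R1} give a second bound:
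\begin{equation}\label{X2}
X\lesssim R^{2\sigma}\sum_{j\ge0}\sup_{[j,j+1]}|H|^2\lesssim R^{2\sigma}(1+r)\|H\|_2^2 .
\end{equation}
Here we used $\sup_J|H|^2\le\int_J(|H|^2+2|HH'|)$ on unit intervals $J$, and $\|H'\|_2\le r\|H\|_2$. If $r\le1$, or if $\kappa=\infty$, then \eqref{X2} implies \eqref{main}. Otherwise we combine \eqref{X1} and \eqref{X2}, noting that
$$\min\{r,R^k\}\le r^\theta R^{k(1-\theta)}=(rR)^\theta=2^{\ell\theta}.$$
The claim follows.

Lemma \ref{loc}, \eqref{tail} and \eqref{main} yield
$$\|F_\ell(t\SL)\|_{p\to p}\lesssim2^{\ell(n\gamma+\theta/2)}\|F_\ell\|_2+2^{-\ell n/2}\|F\|_2 .$$
Summing in $\ell$ proves (i).

For (ii) we use \cite[Theorem 4.4]{COSY}. On a doubling space of exponent $n'$, assume finite propagation speed, their condition ${\rm(E_{p,2})}$, and the estimate in (i) on $L^r$, $p\le r\le p'$, for $\beta>\max\{n'\gamma,1/2\}$. The theorem then gives the conclusion of (ii) for the same range of $\beta$. We take $n'\ge n$ such that $n'\gamma$ is the threshold in Theorem B. Condition ${\rm(E_{p,2})}$ follows from \eqref{R3} and \cite[Proposition 2.3]{COSY}. The estimate in (i) extends to $p\le r\le p'$ by duality and interpolation. \hfill$\Box$

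\medskip
\noindent{\bf Proof of Corollary \ref{upper}.}
The function $(1-s^2)_+^z$ belongs to $W^{\beta,2}$ for $\beta<\operatorname{Re}z+1/2$, with norm growing polynomially in $\operatorname{Im}z$. This gives the first assertion. It also bounds $S_R^z(L)$ on $L^1$ for $\operatorname{Re}z>\frac n2-\frac1{2(1+\kappa)}$. On $L^2$ the norm is at most one for $\operatorname{Re}z\ge0$. Stein's interpolation theorem \cite{St} and duality give the second assertion. \hfill$\Box$

\section{Endpoint estimates for Bochner--Riesz means}\label{sec5}

Assertion (i) of Theorem A rests on the following bound.

\begin{theorem}\label{endpoint}
If $\operatorname{Re}z=n/2$, then $\sup_{R>0}\|S_R^z(L)\|_{1\to1}\le C|z|^C$.
\end{theorem}

We need a variant of \cite[Lemma 2.1]{T1} and \cite[Lemma 5.4]{COSY}. Put
$$F(s)=(1-s^2)_+^z,\qquad\Theta(u)=|u|(1+|u|)^{-n-2}.$$
In this section implicit constants may grow polynomially in $|z|$.

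\begin{lemma}\label{dec}
For every $N\ge1$ there is an even Schwartz function $m_N$ with $\supp\hat m_N\subset[-N,N]$ and
$$|F(s)-m_N(s)|\lesssim N^{-n/2}\,\Theta(N(s-1)),\qquad s\ge0 .$$
\end{lemma}

\noindent{\bf Proof.}
Let $\varphi$ be even, with $\hat\varphi\in C_c^\infty(-1,1)$ equal to one near the origin. Put $\varphi_N=N\varphi(N\cdot)$ and $H=F-F*\varphi_N$. We claim that for $s\ge0$ and $b=|s-1|$,
\begin{equation}\label{Hbd}
|H(s)|+N^{-1}|H'(s)|\lesssim N^{-n/2}(1+Nb)^{-n-2}.
\end{equation}
The function $F$ is $C^1$, and $|F^{(j)}(s)|\lesssim\big||s|-1\big|^{n/2-j}$ for $s\ne\pm1$. If $Nb\le1$, the cases $j=0,1$ give \eqref{Hbd} directly. If $Nb>1$, fix a large $J$. As a function of $u$, $F(s-u)$ differs from its Taylor polynomial of degree $J-1$ at $u=0$ by $O(b^{n/2-J}|u|^J)$, for all $u\in\RR$. The moments of $\varphi$ of positive order vanish, so $|H(s)|\lesssim N^{-n/2}(Nb)^{n/2-J}$. The derivative is treated in the same way. This proves \eqref{Hbd}.

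Let $\psi_N(s)=\psi(N(s-1))+\psi(N(s+1))$, so that $\psi_N(1)\ge1$, and define
$$m_N=F*\varphi_N+H(1)\psi_N/\psi_N(1).$$
Then $F-m_N$ also satisfies \eqref{Hbd}, and it vanishes at $s=1$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{endpoint}.}
Fix $y\in M$ and let $\mu_y(I)$ be the value of the kernel of $E(I)$ at $(y,y)$. The kernel of $H(\SL)$, with second variable $y$, has squared $L^2$ norm $\int|H|^2d\mu_y$. Proposition \ref{restr} with $p=1$ and \eqref{tauexp} give, uniformly in $y$,
\begin{equation}\label{mu}
\mu_y[0,\la]\lesssim\la^n,\qquad
\mu_y[\la,\la+1]\lesssim(1+\la)^{n-1},\qquad
\frac{d\mu_y}{d\la}\lesssim\la^{n-1}e^{C\la}.
\end{equation}
Let $\mathcal K$ be the kernel of $S_R^z(L)=F(\SL/R)$. By the Cauchy--Schwarz inequality, the integral of $|\mathcal K(\cdot,y)|$ over $d(x,y)\le1/R$ is $O(1)$.

Let $N$ run over $1,2,4,\dots$. Where $d(x,y)>N/R$, Lemma \ref{loc} shows that $\mathcal K$ coincides with the kernel of $(F-m_N)(\SL/R)$. Therefore, by Lemma \ref{dec},
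\begin{align*}
\int_{N/R<d(x,y)\le2N/R}|\mathcal K(x,y)|\,dx
&\lesssim R^{-n/2}\Big(\int_0^\infty\Theta^2\big(N(\la/R-1)\big)\,d\mu_y(\la)\Big)^{1/2}\\
&\lesssim N^{-1/2}+b_N^{1/2},
\end{align*}
where
$$b_N=R^{-n}\int_0^{2R}\Theta^2\big(N(\la/R-1)\big)\,d\mu_y(\la).$$
The range $\la>2R$ was estimated by the first bound in \eqref{mu}. It remains to show that $\sum_Nb_N^{1/2}\lesssim1$.

The third bound in \eqref{mu} gives
\begin{equation}\label{bN}
b_N\lesssim e^{C_1R}/N
\end{equation}
for some $C_1\ge1$. This settles the case $R\le1$. For $R\ge1$ we distinguish three ranges.

If $N\le R$, the integrand has width $R/N\ge1$, and the second bound in \eqref{mu} gives $b_N\lesssim1/N$. If $N>e^{C_1R}$, we use \eqref{bN}. Both ranges contribute $O(1)$.

There remain the values $R<N\le e^{C_1R}$, and there are $O(R)$ of them. Since $\Theta$ vanishes at the origin,
$$\sum_{N>R}\Theta^2\big(N(\la/R-1)\big)\lesssim(1+|\la-R|)^{-2}.$$
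The second bound in \eqref{mu} now gives $\sum_{N>R}b_N\lesssim R^{-1}$. Hence
$$\sum_{R<N\le e^{C_1R}}b_N^{1/2}\lesssim R^{1/2}\Big(\sum_{N>R}b_N\Big)^{1/2}\lesssim1 .$$
The theorem follows on taking the supremum over $y$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem A (i).}
Interpolate between Theorem \ref{endpoint} and the $L^2$ bound on $\operatorname{Re}z=0$, using \cite{St}. This gives the result for $\delta=n\gamma$ and $1\le p\le2$. The case $p>2$ follows by duality. Means of higher order are averages of means of order $n\gamma$. \hfill$\Box$

\part{Long-lived waves and necessary conditions}

\section{From sojourn times to lower bounds}\label{sec6}

We say that $\phi$ is a \emph{bump of width $\eps$ near $\la$} if it is supported in a subinterval of $[\la-1,\la+1]$ of length $3\eps$ and $|\phi^{(j)}|\le C_j\eps^{-j}$ for all $j$. The constants $C_j$ will be independent of $\la$ and $\eps$. The main result of this section is a converse to Lemma \ref{loc}.

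\begin{theorem}\label{lower}
There is $C_0$ with the following property. Let $\la\ge2$ and $\tau(\la)\ge C_0$. Then there exist $\eps\lesssim1/\tau(\la)$, a bump $\phi$ of width $\eps$ near $\la$, and a function $f$ supported in $K$ with $\|f\|_2=1$, such that for $1\le p<2$
\begin{equation}\label{low}
\|\phi(\SL)f\|_p\gtrsim N^{n\gamma}\la^{-(2n-1)\gamma},\qquad N=\la/\eps\gtrsim\la\tau(\la).
\end{equation}
\end{theorem}

The proof uses two lemmas. For an interval $I$ put
$$m(I)=\|P_KE(I)P_K\|_{2\to2}=\|P_KE(I)\|_{2\to2}^2 .$$
This quantity is subadditive, and $m(I)\le\int_I\tau$. The first lemma selects a spectral window so narrow that waves in it have time to leave $K$, but still wide enough to be excited from $K$.

\begin{lemma}\label{window}
If $\la\ge2$ and $\tau(\la)$ is large enough, there is an interval $I$ such that
$$|I|\lesssim1/\tau(\la),\qquad3I\subset[\la-1,\la+1],\qquad m(I)\ge\tfrac1{100},\qquad m(3I)\le\tfrac6{100}.$$
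Here $3I$ is the concentric interval of triple length.
\end{lemma}

\noindent{\bf Proof.}
Write $\tau=\tau(\la)$. By \eqref{UU} there is $u=U(\la)a$ with $\|a\|_2=1$ and $\|P_Ku\|_2^2\ge\tau/2$. Let $s=c\tau$ with $c$ small. We may assume $s\ge\rho+5$. Multiply $u$ by a smooth cutoff at scale $s$, equal to one on $M_s$ and supported in $M_{2s}$, and call the result $v$. By Lemma \ref{out},
$$\|v\|_2^2\le\|P_Ku\|_2^2+Cs\le2\|P_Kv\|_2^2,\qquad
\|(L-\la^2)v\|_2\lesssim\la s^{-1/2}\lesssim\frac\la\tau\|v\|_2 .$$
Let $I_0=[\la-C'/\tau,\la+C'/\tau]$ with $C'$ large. The spectral theorem gives $\|v-E(I_0)v\|_2\le\|v\|_2/5$. Hence
$$\|P_KE(I_0)v\|_2\ge(2^{-1/2}-\tfrac15)\|v\|_2\ge\tfrac12\|v\|_2,$$
so $m(I_0)\ge1/4$.

Given $I_j$, divide $3I_j$ into six intervals of length $|I_j|/2$. If one of them has $m\ge1/100$, call it $I_{j+1}$; otherwise stop. All the intervals $3I_j$ lie within $O(|I_0|)$ of $\la$. The process terminates, because $m(I_j)\lesssim e^{C\la}|I_j|$ by \eqref{tauexp}. The last interval has the required properties. \hfill$\Box$

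\medskip
The second lemma says that the part outside $K$ is spread out, however strong the trapping.

\begin{lemma}\label{spread}
Let $\la\ge2$, let $\phi$ be a bump of width $\eps$ near $\la$, and let $f$ be supported in $K$ with $\|f\|_2=1$. Then $w=\phi(\SL)f$ satisfies
\begin{gather*}
\|w\|_{L^2(M_s\setminus K)}\lesssim(s\eps)^{1/2},\\
|w(x)|\lesssim\la^{(n-1)/2}\eps^{1/2}|x|^{-(n-1)/2}\qquad\text{for }|x|\ge2(\rho+5).
\end{gather*}
\end{lemma}

\noindent{\bf Proof.}
We begin with Kato's smoothing argument \cite{Ka}. Put $h(s)=P_AU(s)U(s)^*f$. By Lemma \ref{out} and \eqref{UU},
$$\int_0^\infty\|h(s)\|_2^2\,ds\lesssim\int_0^\infty\|U(s)^*f\|_2^2\,ds=1 .$$
For almost every $\mu>0$,
$$2\mu P_AG_\pm(\mu)f=\int_0^\infty\Big(\frac1{s-\mu\mp i0}-\frac1{s+\mu}\Big)h(s)\,ds .$$
The Hilbert transform is bounded on $L^2$ with values in a Hilbert space, so
$$\int_0^\infty\mu^2\|P_AG_\pm(\mu)f\|_2^2\,d\mu\lesssim1 .$$
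Let $g_\pm(\mu)$ be as in \eqref{ext}. These functions are supported in $\{|x|\le\rho+5\}$. Since $\eps\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{gint}
\int_{\supp\phi}\|g_\pm(\mu)\|_2\,d\mu\lesssim\eps^{1/2}.
\end{equation}
Outside $K$, formulas \eqref{stone} and \eqref{ext} show that
$$w=\frac1{\pi i}\int\phi(\mu)\,\mu\,\big(G^0_+(\mu)g_+(\mu)-G^0_-(\mu)g_-(\mu)\big)\,d\mu .$$
The first estimate follows from \eqref{AH} and \eqref{gint}, and the second from \eqref{ker} and \eqref{gint}. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{lower}.}
Take $I$ from Lemma \ref{window} and put $\eps=|I|$. Choose a bump $\phi$ with $\mathbf 1_I\le\phi\le\mathbf 1_{3I}$. Choose $f$ supported in $K$ with $\|f\|_2=1$ and $\|E(I)f\|_2^2\ge0.009$. Then $w=\phi(\SL)f$ satisfies
$$\|w\|_2^2\ge0.009,\qquad\|P_Kw\|_2^2\le m(3I)^2\le0.0036 .$$
So $\int_{M\setminus K}|w|^2\ge1/200$. Let $s=c/\eps$ with $c$ small. If $C_0$ is large, then $s\ge2(\rho+5)$, and Lemma \ref{spread} gives
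$$\int_{|x|>s}|w|^2\ge\frac1{400},\qquad\sup_{|x|>s}|w|\lesssim(\la^{n-1}\eps^n)^{1/2}.$$
Since $\int_{|x|>s}|w|^2\le\|w\|_p^p\sup_{|x|>s}|w|^{2-p}$, we conclude that
$$\|w\|_p\gtrsim(\la^{n-1}\eps^n)^{-\gamma}=N^{n\gamma}\la^{-(2n-1)\gamma}.$$
This is \eqref{low}. \hfill$\Box$

\section{Necessary conditions for Bochner--Riesz summability}\label{sec7}

We use the classical subordination formula in the following form.

\begin{lemma}\label{sub}
Let $\delta\ge0$, let $\phi$ be a bump of width $\eps$ near $\la\ge2$, and put $N=\la/\eps$. There is a measure $\nu$ on $(0,\la+1]$, of total variation $O(N^\delta)$, such that
$$\phi(\SL)=\int S_R^\delta(L)\,d\nu(R).$$
\end{lemma}

\noindent{\bf Proof.}
The function $H(s)=\phi(\sqrt s)$ is a smooth bump at scale $\la\eps$ around a point $s_0$ comparable to $\la^2$. Let $H_\delta$ be its right-sided Weyl derivative of order $\delta+1$. It vanishes to the right of $\supp H$, and
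$$|H_\delta(s)|\lesssim(\la\eps)^{-\delta-1}\big(1+|s-s_0|/(\la\eps)\big)^{-\delta-2}.$$
For $u\ge0$ we have
$$H(u)=\frac1{\Gamma(\delta+1)}\int_0^\infty(1-u/s)_+^\delta\,s^\delta H_\delta(s)\,ds .$$
Finally, $\int_0^\infty s^\delta|H_\delta(s)|\,ds\lesssim\la^{2\delta}(\la\eps)^{-\delta}=N^\delta$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem C.}
The left inequality is Corollary \ref{upper}. The right one is trivial if $\kappa=0$ or $p=2$. By duality we may therefore assume that $\kappa>0$ and $p<2$.

Suppose that the means of some order $\delta<n\gamma$ are uniformly bounded on $L^p$. The function $f$ of Theorem \ref{lower} has $\|f\|_p\lesssim1$, since $K$ has finite volume. So Lemma \ref{sub} and \eqref{low} give
$$(\la\tau(\la))^{n\gamma-\delta}\lesssim N^{n\gamma-\delta}\lesssim\la^{(2n-1)\gamma}$$
whenever $\la\ge2$ and $\tau(\la)\ge C_0$. Let $\la\to\infty$ along a sequence that realizes $\kappa$. We find that $\kappa<\infty$ and $(1+\kappa)(n\gamma-\delta)\le(2n-1)\gamma$. \hfill$\Box$

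\medskip
\noindent{\bf Proof of Theorem A (ii).}
The first assertion follows from Theorem C. For the second, let $\mathcal X$ be the Fr\'echet space of functions in $\bigcap_jD(L^j)$ that are supported in $M_{\rho+6}$, with the norms $\|(1+L)^jf\|_2$. Its elements are smooth.

Suppose that $\limsup_{R\to\infty}\|S_R^\delta(L)f\|_p<\infty$ for every $f\in\mathcal X$. The sets
$$\Big\{f\in\mathcal X:\ \sup_{R\ge i}\|S_R^\delta(L)f\|_p\le i\Big\},\qquad i=1,2,\dots,$$
are closed by Fatou's lemma, and they cover $\mathcal X$. By Baire's theorem there are $R_0$ and $j$ such that
\begin{equation}\label{baire}
\|S_R^\delta(L)f\|_p\lesssim\|(1+L)^jf\|_2,\qquad R\ge R_0,\quad f\in\mathcal X .
\end{equation}

Take $\phi$ and $f$ from Theorem \ref{lower}, with $\la$ large. Put $f_1=\Phi_\la(\SL)f$ and $\phi_1=\phi/\Phi_\la$. Then $f_1\in\mathcal X$ and $\|(1+L)^jf_1\|_2\lesssim\la^{2j}$. Moreover $\phi_1$ is a bump of width $\eps$ near $\la$.

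Let $\zeta\in C_c^\infty(\RR)$ be even and equal to one on $[0,R_0]$. The operator $T=1-\zeta(\SL)$ is bounded on $L^p$, by Theorem B (i) with exponent one and interpolation. It annihilates $S_R^\delta(L)$ for $R\le R_0$. For large $\la$, Lemma \ref{sub} therefore gives
$$\phi(\SL)f=T\phi_1(\SL)f_1=T\int_{R>R_0}S_R^\delta(L)f_1\,d\nu(R).$$
By \eqref{low} and \eqref{baire}, $N^{n\gamma-\delta}\lesssim\la^{2j+(2n-1)\gamma}$. Thus $\tau$ is polynomially bounded, contrary to $\kappa=\infty$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem B (iii).}
Assertion (i) with exponent $\beta$ implies $\delta_L(p)\le\max\{0,\beta-1/2\}$. If $\kappa=\infty$, Theorem A therefore forces $\beta\ge n\gamma+1/2$.

If $\kappa=0$, it suffices by Corollary \ref{upper} to recall the lower bound in \eqref{gap}. This is a case of transplantation \cite{KST}. By finite propagation speed, the translates of $S_R^\delta(L)$ towards infinity converge weakly to $S_R^\delta(-\Delta)$ when $\delta>0$. Hence $\delta_L(p)\ge\delta_{-\Delta}(p)\ge n\gamma-1/2$. \hfill$\Box$

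\part{Applications}

\section{Hyperbolic trapping and exterior domains}

By \eqref{stone}, the estimate
\begin{equation}\label{log}
\|P_KG_\pm(\la)P_K\|_{2\to2}\lesssim\la^{-1}\log\la,\qquad\la\ge2,
\end{equation}
implies $\kappa=0$. It is known in the following situations.
\begin{itemize}
\item[(a)] $M$ has no boundary, and the trapped set is hyperbolic and satisfies the pressure condition $\mathcal P(1/2)<0$ of Nonnenmacher and Zworski \cite{NZ}.
\item[(b)] $M$ is the exterior of finitely many strictly convex obstacles satisfying Ikawa's conditions, with the Dirichlet condition \cite{Ik,B4}.
\item[(c)] $M$ is the exterior of a non-trapping obstacle, with the Dirichlet condition \cite{B3}. Here the logarithm is not needed.
\end{itemize}

\begin{coro}
In cases {\rm(a)} and {\rm(b)}, $\delta_L(p)=n\gamma-1/2$ for $1\le p\le p_0$. In case {\rm(c)} the same holds for every admissible $p$. In all three cases, condition \eqref{hor} with $\beta>n/2$ implies that $F(\SL)$ is bounded on $L^r(M)$ for $1<r<\infty$.
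\end{coro}

\noindent{\bf Proof.}
In case (a) the manifold $M_\flat$ is closed, and in case (b) its boundary is strictly geodesically concave. Apply Theorem B. \hfill$\Box$

\section{Stable trapping}

\begin{lemma}\label{quasi}
Let $u\in D(L)$ be supported in $K$, with $\|u\|_2=1$ and $\|(L-\la^2)u\|_2\le\eps\la$, where $0<\eps<\la/2$. Then $\tau\ge1/(6\eps)$ at some point within $2\eps$ of $\la$.
\end{lemma}

\noindent{\bf Proof.}
For $I=[\la-2\eps,\la+2\eps]$ we have $\|u-E(I)u\|_2\le1/2$. Hence $3/4\le m(I)\le\int_I\tau$. \hfill$\Box$

\medskip
So $\kappa=\infty$ whenever there are quasimodes with supports in a fixed compact set and errors $O(\la^{-\infty})$. Such quasimodes exist near a non-resonant elliptic closed geodesic \cite{R2}, and near suitable elliptic periodic reflected rays \cite{CP}. The following explicit family goes back to Ralston \cite{R1}; see also \cite[Section 8]{GHS}.

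\begin{proposition}\label{radial}
Give $\RR^n$ the metric $dr^2+a(r)^2d\omega^2$, where $a$ is smooth and positive on $(0,\infty)$, and $a(r)=r$ outside a compact subset of $(0,1)$. If $a'>0$ everywhere, then $\kappa=0$. If $a'<0$ somewhere, then $\kappa=\infty$.
\end{proposition}

\noindent{\bf Proof.}
In the first case the metric is non-trapping. In the second there is a compact interval $J\subset(0,1)$ on which the minimum of $a^{-2}$ is smaller than both endpoint values. Let $Y$ be a spherical harmonic with eigenvalue $h^{-2}$. On functions $a^{-(n-1)/2}v(r)Y(\omega)$, the operator $h^2L$ acts as
$$-h^2\partial_r^2+a^{-2}+h^2V,$$
where $V$ is smooth on $J$ and independent of $h$. As $h\to0$, its lowest Dirichlet eigenvalue on $J$ tends to $\min_Ja^{-2}$. By Agmon's estimate, the normalized eigenfunction and its derivative are $O(e^{-c/h})$ near the endpoints. Cutting it off there gives quasimodes with $\la$ comparable to $1/h$ and error $O(e^{-c'\la})$. Now apply Lemma \ref{quasi}. \hfill$\Box$

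\begin{coro}
Suppose that $\kappa=\infty$; for example, take $a'<0$ somewhere in Proposition \ref{radial}. If $\beta>(n+1)/2$, condition \eqref{hor} implies that $F(\SL)$ is bounded on $L^r(M)$ for all $1<r<\infty$. For every $\beta<(n+1)/2$ this implication is false.
\end{coro}

\noindent{\bf Proof.}
The first assertion is Theorem B (ii) with $p=1$. For the second we may assume $\beta>1/2$. Choose $p\in(1,2)$ with $\beta-1/2<n\gamma$. For the bumps of Theorem \ref{lower}, the supremum in \eqref{hor} is $O(N^{\beta-1/2})$, while
$$\|\phi(\SL)\|_{p\to p}\gtrsim N^{n\gamma}\la^{-(2n-1)\gamma}.$$
Along a suitable sequence $N$ grows faster than every power of $\la$, so the ratio of the two quantities is unbounded. By the closed graph theorem, some $F$ satisfies \eqref{hor} although $F(\SL)$ is unbounded on $L^p(M)$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{AH} S. Agmon and L. H\"ormander, Asymptotic properties of solutions of differential equations with simple characteristics, J. Analyse Math. 30 (1976).

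\bibitem{Ar} S. Ariturk, Neumann spectral cluster estimates outside convex obstacles, arXiv:1007.0230.

\bibitem{B1} N. Burq, D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel, Acta Math. 180 (1998).

\bibitem{B2} N. Burq, Lower bounds for shape resonances widths of long range Schr\"odinger operators, Amer. J. Math. 124 (2002).

\bibitem{B3} N. Burq, Semi-classical estimates for the resolvent in nontrapping geometries, Int. Math. Res. Not. (2002).

\bibitem{B4} N. Burq, Smoothing effect for Schr\"odinger boundary value problems, Duke Math. J. 123 (2004).

\bibitem{BGH} N. Burq, C. Guillarmou and A. Hassell, Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics, Geom. Funct. Anal. 20 (2010).

\bibitem{CP} F. Cardoso and G. Popov, Quasimodes with exponentially small errors associated with elliptic periodic rays, Asymptot. Anal. 30 (2002).

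\bibitem{CV} F. Cardoso and G. Vodev, Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds II, Ann. Henri Poincar\'e 3 (2002).

\bibitem{CHSY} P. Chen, D. He, A. Sikora and L. Yan, Herz versus Fefferman: symmetric and asymmetric Bochner--Riesz theory, arXiv:2608.09247.

\bibitem{COSY} P. Chen, E.M. Ouhabaz, A. Sikora and L. Yan, Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner--Riesz means, J. Anal. Math. 129 (2016); arXiv version, February 2012.

\bibitem{Ch} M. Christ, Weak type endpoint bounds for Bochner--Riesz multipliers, Rev. Mat. Iberoamericana 3 (1987).

\bibitem{DOS} X.T. Duong, E.M. Ouhabaz and A. Sikora, Plancherel-type estimates and sharp spectral multipliers, J. Funct. Anal. 196 (2002).

\bibitem{DZ} S. Dyatlov and M. Zworski, Mathematical Theory of Scattering Resonances, Amer. Math. Soc., 2019.

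\bibitem{F} C. Fefferman, A note on spherical summation multipliers, Israel J. Math. 15 (1973).

\bibitem{GHS} C. Guillarmou, A. Hassell and A. Sikora, Restriction and spectral multiplier theorems on asymptotically conic manifolds, Anal. PDE 6 (2013).

\bibitem{He} C. Herz, On the mean inversion of Fourier and Hankel transforms, Proc. Nat. Acad. Sci. USA 40 (1954).

\bibitem{Ho} L. H\"ormander, Estimates for translation invariant operators in $L^p$ spaces, Acta Math. 104 (1960).

\bibitem{Ik} M. Ikawa, Decay of solutions of the wave equation in the exterior of several convex bodies, Ann. Inst. Fourier 38 (1988).

\bibitem{IS} A. Ionescu and W. Schlag, Agmon--Kato--Kuroda theorems for a large class of perturbations, Duke Math. J. 131 (2006).

\bibitem{Ka} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).

\bibitem{KST} C. Kenig, R. Stanton and P. Tomas, Divergence of eigenfunction expansions, J. Funct. Anal. 46 (1982).

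\bibitem{NZ} S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, Acta Math. 203 (2009).

\bibitem{R1} J. Ralston, Trapped rays in spherically symmetric media and poles of the scattering matrix, Comm. Pure Appl. Math. 24 (1971).

\bibitem{R2} J. Ralston, On the construction of quasimodes associated with stable periodic orbits, Comm. Math. Phys. 51 (1976).

\bibitem{RV} A. Ruiz and L. Vega, On local regularity of Schr\"odinger equations, Int. Math. Res. Not. (1993).

\bibitem{SS1} H.F. Smith and C.D. Sogge, On the critical semilinear wave equation outside convex obstacles, J. Amer. Math. Soc. 8 (1995).

\bibitem{SS2} H.F. Smith and C.D. Sogge, On the $L^p$ norm of spectral clusters for compact manifolds with boundary, Acta Math. 198 (2007).

\bibitem{So1} C.D. Sogge, On the convergence of Riesz means on compact manifolds, Ann. of Math. 126 (1987).

\bibitem{So2} C.D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, J. Funct. Anal. 77 (1988).

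\bibitem{St} E.M. Stein, Interpolation of linear operators, Trans. Amer. Math. Soc. 83 (1956).

\bibitem{T1} T. Tao, Weak-type endpoint bounds for Riesz means, Proc. Amer. Math. Soc. 124 (1996).

\bibitem{T2} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, Duke Math. J. 96 (1999).

\bibitem{Th} S. Thangavelu, Lectures on Hermite and Laguerre Expansions, Princeton Univ. Press, 1993.

\bibitem{Zh} Z. Zhang, Strichartz and spectral projection estimates on asymptotically conic manifolds, arXiv:2605.07629.

\end{thebibliography}

\end{document}
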